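\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Ollivier--Ricci Curvature on Length Spaces]{Ollivier--Ricci Curvature on Length Spaces:\\ Normed Tangents and Quasi-Isometric Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
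We prove that if a length space has almost non-negative Ollivier--Ricci curvature over a long range of scales, with respect to non-degenerate random walks, then every ball contains a ball of comparable radius which is close to a ball in a finite-dimensional normed space. No symmetry of the space or of the walks is assumed. At small scales, this gives a normed tangent cone at almost every point. At large scales, it shows that every bounded-degree graph quasi-isometric to a non-virtually-abelian nilpotent group has uniformly negative curvature at all large times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Brena and Bru\`e \cite{BB} showed that a virtually nilpotent group has negative Ollivier--Ricci curvature at large scales unless it is virtually abelian. Such a group looks like a Carnot group from far away. Their theorem therefore says that, among these limit geometries, curvature selects the normed spaces. Their proof depends on the group, since the Kantorovich potential is written in Malcev coordinates.

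We show that the conclusion holds without the group. On any length space, non-negative curvature produces normed geometry.

\subsection{Ollivier--Ricci curvature on length spaces}
All balls $B(x,r)$ are closed, and $W_1$ is the $1$-Wasserstein distance. A random walk on a metric space is a family of Borel probability measures $(m_x)$. Its curvature, introduced by Ollivier \cite{Oll09}, is
\[
\kappa(x,y)=1-\frac{W_1(m_x,m_y)}{d(x,y)}\qquad\text{for }x\ne y .
\]
The walk $m_x=\delta_x$ has zero curvature on every space, so some non-degeneracy is needed. Fix a function $\theta:(0,1]\to(0,1]$ and a constant $M\ge1$.

\begin{defn}\label{def:walk}
Let $X$ be a complete separable length space, $\Omega\subseteq X$, $r>0$ and $\delta\in[0,1)$. A \emph{$(\theta,M,\delta)$-walk at scale $r$ on $\Omega$} is a family $(m_x)_{x\in\Omega}$ of probability measures on $X$ such that
\begin{enumerate}[label=(W\arabic*)]
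\item\label{W1} $\int d(x,z)^2\,dm_x(z)\le M^2r^2$ for $x\in\Omega$;
\item\label{W2} $m_x(B(y,sr))\ge\theta(s)$ for $x\in\Omega$, $y\in B(x,r)$ and $s\in(\delta,1]$;
\item\label{W3} $W_1(m_x,m_y)\le(1+\delta)d(x,y)+\delta r$ for $x,y\in\Omega$.
\end{enumerate}
\end{defn}

The first two conditions say that a step has size about $r$ and can go in every direction. The third is the curvature assumption. It is weaker than $\kappa\ge-\delta$.

\begin{ex}
If $\mm$ is a doubling measure, its normalized restrictions to the balls $B(x,r)$ satisfy \ref{W1} and \ref{W2} with data independent of $r$. This is the basic example of \cite{Oll09}. The same holds for heat kernels with two-sided Gaussian bounds, at time $r^2$. On a finite-dimensional normed space, the uniform measures on balls also satisfy \ref{W3} with $\delta=0$, as one sees by translating.
\end{ex}

Let $V$ be a normed space. A ball $B(z,r)$ is \emph{$\eps$-normed, with model $V$}, if there is a map $B(z,r)\to B_V(0,r)$ which sends $z$ to $0$, changes distances by at most $\eps r$, and has $\eps r$-dense image. Our main result is the following.

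\begin{theorem}\label{thm:main}
For all $\theta$, $M$ and $\eps>0$ there is $\delta>0$ with the following property. Let $X$ be a complete separable length space, $o\in X$ and $0<R\le\diam X$. Assume that for every $r\in[\delta R,R]$ there is a $(\theta,M,\delta)$-walk at scale $r$ on $B(o,R)$. Then $B(o,R)$ contains an $\eps$-normed ball of radius at least $\delta R$. Its model $V$ satisfies
\[
1\le\dim V\le\lceil\log_2(1/\theta(1/4))\rceil .
\]
\end{theorem}

The walks need not be reversible, and walks at different scales need not be related. Every norm occurs as a model, by the example above. One cannot prescribe the center of the good ball: reflected Brownian motion on $[0,\infty)$ has non-negative curvature, but balls centered at $0$ are far from normed.

\subsection{Curvature at large scales}
On a connected graph, let $P^n_x$ be the law at time $n$ of the $1/2$-lazy simple random walk started at $x$. The graph has \emph{non-negative curvature} if $W_1(P^1_x,P^1_y)\le d(x,y)$ for all $x,y$.

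Curvature can change sign when edges are added or removed. One may therefore ask whether some irregular modification of the Heisenberg group, with no symmetries left, has non-negative curvature. The answer is no, even asymptotically.

\begin{theorem}\label{thm:groups}
Let $G$ be a connected graph of bounded degree which is quasi-isometric to a finitely generated group $\Gamma$.
\begin{enumerate}
\item If $\Gamma$ is virtually nilpotent and not virtually abelian, there is $c>0$ such that for every $n\ge1/c$ there are vertices $x,y$ with
\[
W_1(P^n_x,P^n_y)>(1+c)\,d(x,y)+c\sqrt n .
\]
\item If $G$ has non-negative curvature, then $\Gamma$ is virtually abelian.
\end{enumerate}
\end{theorem}

For Cayley graphs, negative curvature at large scales is the theorem of \cite{BB}, which answers \cite[Problem C]{Oll10}. For transitive graphs, item (2) follows from \cite{BB} and the work of Brena, Hutchcroft and M\"unch \cite{BHM}. Proposition \ref{prop:graphs} below gives a version of Theorem \ref{thm:main} for all graphs with Gaussian bounds, finite or infinite.

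\subsection{Curvature at small scales}
A \emph{tangent cone} of $X$ at $x$ is a pointed Gromov--Hausdorff limit of $(X,d/r_i,x)$ with $r_i\to0$.

\begin{theorem}\label{thm:tangents}
Let $X$ be a complete length space with more than one point, and let $\mm$ be a doubling measure on $X$. Assume that there are $\theta,M$ such that, for every $\delta>0$ and all sufficiently small $r$, there is a $(\theta,M,\delta)$-walk at scale $r$ on $X$. Then at $\mm$-almost every point some tangent cone is a finite-dimensional normed space.

In particular, if $X$ is Ahlfors $Q$-regular, then $Q$ is an integer. If $X$ is bi-Lipschitz to a Carnot group, then that group is abelian.
\end{theorem}

Thus the theorem applies to any doubling length space on which the curvature of Ollivier's ball walk of radius $r$ is at least $-o(1)$ as $r\to0$.

\subsection{Strategy of the proof}
Consider first the real Heisenberg group with a left-invariant walk. Its first coordinate is $1$-Lipschitz and increases at unit speed along the lines $t\mapsto g\exp(tX_1)$. If the curvature were non-negative, equality would hold in Kantorovich duality for two points on one such line. An optimal coupling would then move mass only along these lines, as observed in \cite{BB}. We show that this forces nearby lines to stay close forever. In the Heisenberg group they can separate like $\sqrt t$.

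In general there are no coordinates to start from, and geodesics may branch. By compactness we may assume non-negative curvature at all scales. We then proceed in three steps, changing the base point and the scale whenever needed.
\begin{enumerate}
\item A line along which no curvature is felt propagates to a family of lines through all points. The quotient by this family is again non-negatively curved (Section \ref{sec:pencils}).
\item Repeated quotients give a first coordinate. Any system of coordinates can be improved to a submetry onto a normed space (Section \ref{sec:charts}).
\item If this submetry is not injective, we find one more coordinate (Section \ref{sec:rank}).
\end{enumerate}
The third step is the main one. It replaces the splitting theorem, and it is where sub-Riemannian and fractal geometries are excluded.

\subsection{Tangent cones and curvature}
Cheeger and Colding \cite{CC} proved that Ricci limit spaces have Euclidean tangent cones almost everywhere. For $\mathsf{RCD}$ spaces, Gigli, Mondino and Rajala \cite{GMR} found a Euclidean tangent at almost every point, and Mondino and Naber \cite{MN} proved uniqueness and rectifiability. Theorem \ref{thm:tangents} is the analogue of \cite{GMR} for Ollivier's curvature. We borrow from these works the scheme of taking tangents of tangents until the dimension stops increasing. Their main tools, the Bochner inequality and the splitting theorem, are not available here. For the failure of curvature bounds on sub-Riemannian manifolds, see \cite{DM,RS}.

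On graphs, the monotonicity of the Laplacian along the gradient lines of a Lipschitz function is due to M\"unch and Wojciechowski \cite{MW}. Harmonic functions which attain their Lipschitz constant at every vertex were used by Hua and M\"unch \cite{HuaM} and by Hehl and M\"unch \cite{HehlM}. Lemma \ref{lem:tight} and Proposition \ref{prop:sharp} are continuous relatives of their arguments. Polynomial growth of bounded-degree graphs of non-negative curvature was recently proved by Bai, Cheng and Hua \cite{BCH} and by Ding, Liu and Zhou \cite{DLZ}. We use it only for Theorem \ref{thm:groups}(2).

Three limitations should be stated. We do not prove uniqueness of tangent cones or rectifiability. The constant $\delta$ comes from compactness and is not explicit. Finally, for general graphs we assume Gaussian bounds, which we do not derive from curvature.

\section{Setting}

\subsection{Admissible spaces}
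Let $\DD=\{2^j:j\in\ZZ\}$.

\begin{defn}
An \emph{admissible space} is a proper geodesic space $Y$ together with a $(\theta,M,0)$-walk $(m^r_x)_{x\in Y}$ at each scale $r\in\DD$, where $\theta$ and $M$ do not depend on $r$.
\end{defn}

For a Lipschitz function $g$ set $P_rg(x)=\int g\,dm^r_x$. By \ref{W3} and \ref{W1},
\begin{equation}\label{eq:P}
\Lip(P_rg)\le\Lip(g),\qquad |P_rg-g|\le Mr\Lip(g).
\end{equation}
For a finite word $w=(r_1,\dots,r_j)$ in $\DD$, possibly empty, write $P_w=P_{r_1}\cdots P_{r_j}$. There are countably many words.

By \ref{W2}, at most $1/\theta(1/4)$ disjoint balls of radius $r/4$ have their centers in $B(x,r)$. So $B(x,r)$ is covered by that many balls of radius $r/2$. Hence $Y$ has the following property with $n=\lceil\log_2(1/\theta(1/4))\rceil$.
\begin{itemize}
\item[$(D_n)$] There is $C$ such that, for all $r>0$ and $\eps\in(0,1)$, an $\eps r$-separated subset of a ball of radius $r$ has at most $C\eps^{-n}$ points.
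\end{itemize}
A geodesic space with property $(D_0)$ is a point.

\subsection{Limits}
\begin{lemma}\label{lem:compact}
Let $(X_i,o_i)$ be pointed complete separable length spaces, $\delta_i\to0$ and $L_i\to\infty$. Assume that for each $r\in\DD$ and all large $i$ there is a $(\theta,M,\delta_i)$-walk $m^{i,r}$ at scale $r$ on $B(o_i,L_i)$. Then a subsequence converges in the pointed Gromov--Hausdorff sense to an admissible space $Y$ with data $\theta,M$. Moreover $m^{i,r}_{x_i}\to m^r_x$, weakly and with first moments, whenever $x_i\to x$.
\end{lemma}

\begin{proof}
By the covering argument above, for fixed $L$ and $\eta$ the ball $B(o_i,L)$ is covered by a bounded number of $\eta$-balls when $i$ is large. Gromov's compactness theorem gives a proper geodesic limit $Y$. By \ref{W1}, the measures $m^{i,r}_{x_i}$, transferred to $Y$ by Gromov--Hausdorff approximations, are tight and have uniformly integrable first moments. A diagonal argument defines $m^r_x$ for all $r\in\DD$ and all $x$ in a countable dense set. Condition \ref{W3} extends the definition and the convergence to all $x$, and it passes to the limit. Conditions \ref{W1} and \ref{W2} pass to the limit by semicontinuity.
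\end{proof}

An admissible space can be rescaled by $\lambda\in\DD$. We multiply the distance and all Lipschitz functions by $\lambda$, and regard $m^r$ as the walk at scale $\lambda r$.

Let $\mathcal L(Y)$ be the smallest collection of admissible spaces which contains $Y$ and is closed under rescaling and under the limits of Lemma \ref{lem:compact}, with arbitrary base points. We call its members the \emph{limits of $Y$}. A limit of a limit of $Y$ is a limit of $Y$. By a diagonal argument, the metric space underlying a limit of $Y$ is a pointed Gromov--Hausdorff limit of rescalings of $Y$. Property $(D_n)$ is inherited by limits.

After passing to a subsequence, we can carry other objects to the limit.
\begin{itemize}
\item Uniformly Lipschitz maps, normalized by additive constants if necessary, and unit speed geodesics converge by the Arzel\`a--Ascoli theorem. If $g_i\to g$, then $P_wg_i\to P_wg$.
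\item Closed relations $R_i\subseteq Y_i\times Y_i$ converge in the sense of Kuratowski to a closed relation $R$. It consists of the limits of pairs in $R_i$.
\item Couplings of $m^r_{x_i}$ and $m^r_{y_i}$ converge by tightness. If they are concentrated on $R_i$, their limit is concentrated on $R$.
\end{itemize}

\subsection{Charts}
A map $h$ is \emph{$C$-co-Lipschitz} if $h(B(x,Cr))\supseteq B(h(x),r)$ for all $x$ and $r$. It is a \emph{submetry} if it is $1$-Lipschitz and $1$-co-Lipschitz. An injective submetry is an isometry.

\begin{defn}
A Lipschitz map $h$ from an admissible space to a finite-dimensional vector space is \emph{affine} if $P_rh-h$ is constant for every $r\in\DD$. A \emph{chart of rank $k$} is an affine co-Lipschitz map to a normed space of dimension $k$.
\end{defn}

Charts and affine submetries pass to limits, with the same constants. Lifting a grid shows that a chart on a space with property $(D_n)$ has rank at most $n$.

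\section{Main results restated}

Theorem \ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:exact}
Let $Y$ be an admissible space with property $(D_n)$ and more than one point. Then some limit of $Y$ is isometric to a normed space $V$ with $1\le\dim V\le n$.
\end{theorem}

The main ingredient in its proof is the following alternative.

\begin{theorem}\label{thm:alternative}
Let $Y$ be admissible and let $h:Y\to V$ be an affine submetry onto a normed space of dimension $k\ge0$. Then either $h$ is an isometry, or some limit of $Y$ has a chart of rank $k+1$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main} given Theorem \ref{thm:exact}}
Suppose that there are counterexamples $(X_i,o_i,R_i)$ with $\delta_i\to0$. Rescale so that $R_i=\delta_i^{-1/2}$. The range of scales is then $[\delta_i^{1/2},\delta_i^{-1/2}]$. By Lemma \ref{lem:compact}, a subsequence converges to an admissible space $Y$, which is unbounded because $\diam X_i\to\infty$.

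By Theorem \ref{thm:exact}, rescalings of $Y$ converge to a normed space $V$ of the required dimension. So some ball $B(z,r)\subseteq Y$ is $\eps/2$-normed with model $V$. If $z_i\to z$, then for large $i$ the ball $B(z_i,r)$ is $\eps$-normed and lies in $B(o_i,R_i)$. Also $r\ge\delta_i^{1/2}=\delta_iR_i$. This is a contradiction.\qed

\section{Pencils}\label{sec:pencils}

In this section $Y$ is admissible. Geodesics have unit speed, and a \emph{line} is an isometric embedding of $\RR$.

\begin{defn}
A \emph{pencil} on $Y$ is a closed relation $\preceq$, together with a $1$-Lipschitz function $\ell$ called its \emph{height}, such that whenever $x\preceq y$:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\ell(y)-\ell(x)=d(x,y)$;
\item\label{P2} some geodesic $\gamma$ from $x$ to $y$ is \emph{ascending}, that is, $\gamma(s)\preceq\gamma(t)$ for $s\le t$;
\item\label{P3} for every $r\in\DD$, some coupling $(X,X')$ of $m^r_x$ and $m^r_y$ satisfies $X\preceq X'$ almost surely.
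\end{enumerate}
The pencil is \emph{full} if it has an ascending line.
\end{defn}

Transitivity is not part of the definition. Properties \ref{P1}--\ref{P3} pass to limits.

\begin{lemma}\label{lem:tight}
Let $\mathcal G$ be a non-empty countable family of $1$-Lipschitz functions. Assume that $P_rg$ differs by a constant from a member of $\mathcal G$, for all $g\in\mathcal G$ and $r\in\DD$. Then
\[
x\preceq y\iff g(y)-g(x)=d(x,y)\ \text{ for all }g\in\mathcal G
\]
defines a transitive pencil. Any member of $\mathcal G$ is a height, and every geodesic from $x$ to $y$ with $x\preceq y$ is ascending.
\end{lemma}

\begin{proof}
Only \ref{P3} needs an argument. Let $x\preceq y$ and let $(X,X')$ be an optimal coupling of $m^r_x$ and $m^r_y$. For $g\in\mathcal G$,
\[
\EE\,d(X,X')\le d(x,y)=P_rg(y)-P_rg(x)=\EE\,[g(X')-g(X)] .
\]
Since $g(X')-g(X)\le d(X,X')$, equality holds almost surely.
\end{proof}

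\subsection{Moving a zigzag}
Fix a pencil. A \emph{zigzag} is a sequence $x_0,\dots,x_J$ together with a \emph{pattern}, which specifies for each $j<J$ one valid relation among $x_j\preceq x_{j+1}$ and $x_{j+1}\preceq x_j$. Write $x\sim y$ if $x=y$ or some zigzag joins them. The classes of $\sim$ are the \emph{leaves}. Set
\[
\theta_0=\theta(1/4),\qquad C_0=8M\theta_0^{-1/2}.
\]

\begin{lemma}\label{lem:move}
For every zigzag $x_0,\dots,x_J$ and every $y_0\in Y$, there is a zigzag $y_0,\dots,y_J$ with the same pattern and
\[
d(x_J,y_J)\le C_0\,d(x_0,y_0).
\]
\end{lemma}

It is important that $C_0$ does not depend on $J$.

\begin{proof}
We may assume $J\ge1$ and $s=d(x_0,y_0)>0$. Choose $r\in\DD$ with $s\le r<2s$. Gluing the couplings in \ref{P3} gives a random zigzag $X_0,\dots,X_J$ with the given pattern, in which $X_j$ has law $m^r_{x_j}$.

By \ref{W2}, we have $d(X_0,y_0)\le r/4$ with probability at least $\theta_0$. Let $L=C_0/4$. By \ref{W1} and Chebyshev's inequality, $d(X_J,x_J)>Lr$ has probability at most $\theta_0/4$. Likewise, with probability at most $\theta_0/4$ there is $j<J$ with $d(X_j,x_j)>L\sqrt J\,r$. So some zigzag $x'_0,\dots,x'_J$ with the given pattern satisfies
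\[
d(x'_0,y_0)\le s/2,\qquad d(x'_J,x_J)\le2Ls,\qquad d(x'_j,x_j)\le2L\sqrt J\,s\quad\text{for all }j .
\]
Repeat the construction, stopping if the first point reaches $y_0$. The displacements are bounded by geometric series, so the zigzags converge. The limit is a zigzag with the same pattern, because $\preceq$ is closed. It starts at $y_0$, and its last point is within $4Ls$ of $x_J$.
\end{proof}

\begin{lemma}\label{lem:lines}
If the pencil is full, then through every point $y$ passes a line which lies in the leaf of $y$ and along which $\ell$ increases at unit speed.
\end{lemma}

\begin{proof}
Let $\gamma$ be an ascending line. Lemma \ref{lem:move}, applied to $\gamma(0)\preceq\gamma(i)$, gives $y_i\succeq y$ with $d(y_i,\gamma(i))\le C_0d(y,\gamma(0))$. Ascending geodesics from $y$ to $y_i$ subconverge to an ascending ray starting at $y$. In the same way we obtain an ascending ray ending at $y$. Both rays lie in the leaf of $y$. The $1$-Lipschitz function $\ell$ increases at unit speed along their union, which is therefore a line.
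\end{proof}

\subsection{The quotient}
Define
\[
\rho(x,y)=\inf\Big\{\sum_{j=1}^q d(a_j,b_j)\ :\ x\sim a_1,\ b_1\sim a_2,\ \dots,\ b_q\sim y\Big\}.
\]
Let $Z$ be the metric space obtained by identifying points with $\rho=0$, and let $\pi:Y\to Z$ be the projection. It is $1$-Lipschitz. Every Lipschitz map which is constant on the leaves descends to $Z$ with the same Lipschitz constant. Fix $A\in\DD$ with $A\ge C_0$.

\begin{prop}\label{prop:quotient}
The map $\pi$ is $C_0$-co-Lipschitz, and $Z$ is admissible for the walks
\begin{equation}\label{eq:push}
\bar m^r_{\pi(x)}=\pi_*m^{Ar}_x .
\end{equation}
If the pencil is full and $Y$ has property $(D_n)$, then $Z$ has property $(D_{n-1})$.
\end{prop}

\begin{proof}
Take a chain as in the definition of $\rho(x,y)$, and put $x_1=x$. Suppose that $x_j\sim a_j$. Apply Lemma \ref{lem:move} to a zigzag from $a_j$ to $x_j$, with new starting point $b_j$. We get $x_{j+1}\sim b_j$ with $d(x_j,x_{j+1})\le C_0d(a_j,b_j)$. In the end $x_{q+1}\sim y$ and $d(x,x_{q+1})\le C_0\sum_jd(a_j,b_j)$. Since $Y$ is proper, it follows that the fiber of $\pi(y)$ meets $B(x,C_0\rho(x,y))$. So $\pi$ is $C_0$-co-Lipschitz, and $Z$ is proper. Projecting geodesics from $a_j$ to $b_j$ shows that $Z$ is a length space, hence geodesic.

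By \ref{P3}, the measure $\pi_*m^{r}_x$ is constant on each leaf. By \ref{W3}, $W_1(\pi_*m^r_a,\pi_*m^r_b)\le d(a,b)$. Summing along chains gives
\[
W_1(\pi_*m^r_x,\pi_*m^r_y)\le\rho(x,y).
\]
Thus \eqref{eq:push} is well defined and satisfies \ref{W3}. It satisfies \ref{W1} with constant $AM$. Every point of $B(\pi(x),r)$ has a preimage in $B(x,Ar)$, so it satisfies \ref{W2} with the function $s\mapsto\theta(s/A)$.

For the last claim, take an $\eps r$-separated set of $q$ points in $B(\pi(x),r)$ and lift it to $B(x,C_0r)$. On the line through each lifted point given by Lemma \ref{lem:lines}, mark the points with parameters $0,\eps r,\dots,\lfloor1/\eps\rfloor\eps r$. The marked points form an $\eps r$-separated subset of $B(x,(C_0+1)r)$ with at least $q/\eps$ elements. Hence $q\le C'\eps^{1-n}$.
\end{proof}

\begin{lemma}\label{lem:pullback}
Assume that the pencil is full and that some limit of $Z$ has a chart of rank $k$. Then some limit of $Y$ has a chart of rank $k$. If the height $\ell$ is affine, then some limit of $Y$ has a chart of rank $k+1$.
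\end{lemma}

\begin{proof}
Say that an admissible space $Z'$ \emph{lifts} if there are a limit $Y'$ of $Y$, a map $\pi':Y'\to Z'$ and a $1$-Lipschitz function $\ell'$ on $Y'$ such that:
\begin{itemize}
\item $\pi'$ is $1$-Lipschitz and $C_0$-co-Lipschitz, and satisfies \eqref{eq:push};
\item every point lies on a line inside a fiber of $\pi'$, along which $\ell'$ increases at unit speed;
\item $\ell'$ is affine if $\ell$ is.
\end{itemize}
The space $Z$ lifts. The property is preserved by rescaling and by limits, as one sees by choosing base points in $Y'$ above those in $Z'$. So every limit of $Z$ lifts.

If $\varphi$ is a chart on $Z'$, then $\varphi\circ\pi'$ is a chart on $Y'$, by \eqref{eq:push}. The map $(\varphi\circ\pi',\ell')$ is also co-Lipschitz. Indeed, we can first move so as to reach a prescribed value of $\varphi\circ\pi'$, and then slide along a line in the fiber to reach a prescribed value of $\ell'$. The total distance is at most a constant times the prescribed increment.
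\end{proof}

\section{Construction of charts}\label{sec:charts}

\subsection{The first coordinate}
\begin{prop}\label{prop:first}
If $Y$ is admissible and has more than one point, then some limit of $Y$ has a chart of rank $1$.
\end{prop}

\begin{proof}
We use induction on the integer $n\ge1$ for which $Y$ has property $(D_n)$, for all data $\theta,M$ at once.

Blow up at the midpoint of a non-constant geodesic, keeping track of the distance from its initial point. After replacing $Y$ by the limit, we have a line $\gamma$ and a $1$-Lipschitz function $f$ with $f(\gamma(t))=t$.

For every word $w$, the function $P_wf$ is $1$-Lipschitz and $P_wf-f$ is bounded, by \eqref{eq:P}. Hence $(P_wf-f)(\gamma(t))$ is bounded and non-increasing, so it converges as $t\to+\infty$. Pass to a limit with base points $\gamma(i)$, $i\to\infty$. In this limit, every $P_wf$ increases at unit speed along the limit line. By Lemma \ref{lem:tight}, the family $\{P_wf\}$ defines a full pencil with height $f$. Let $Z$ be its quotient.

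Each function $P_rf-f$ is Lipschitz and constant on the leaves, so it descends to $Z$. If $Z$ is a point, then $f$ is affine. It is co-Lipschitz by Lemma \ref{lem:lines}, and we are done. This case always occurs if $n=1$, by Proposition \ref{prop:quotient}.

Otherwise $Z$ is admissible, has property $(D_{n-1})$, and has more than one point. We conclude by the inductive hypothesis and Lemma \ref{lem:pullback}.
\end{proof}

\subsection{From charts to submetries}
\begin{prop}\label{prop:sharp}
If $Y$ has a chart of rank $k\ge1$, then some limit of $Y$ has an affine submetry onto a normed space of dimension $k$.
\end{prop}

\begin{proof}
Let $h:Y\to\RR^k$ be the chart. Say that a linear functional $\xi\ne0$ is \emph{attained} if through every point passes a line along which $\xi\circ h$ increases at speed $\Lip(\xi\circ h)$. If $\xi$ is attained, it remains attained in every limit, with the same Lipschitz constant.

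We first show that any given $\xi\neq 0$ is attained in some limit. Normalize $f=\xi\circ h$ so that $\Lip(f)=1$. Choose $x_i\ne y_i$ with
\[
f(y_i)-f(x_i)\ge(1-i^{-2})\,d(x_i,y_i).
\]
Rescale so that $d(x_i,y_i)\in[i,2i]$, and take as base point the midpoint of a geodesic from $x_i$ to $y_i$. Along this geodesic, the increments of $f$ differ from arclength by at most $2/i$. In the limit, $f$ increases at unit speed along a line. Since $f$ is affine, $\mathcal G=\{f\}$ defines a full pencil. By Lemma \ref{lem:lines}, $\xi$ is attained.

Apply this successively to a dense sequence $\xi_1,\xi_2,\dots$ of non-zero functionals, and take a limit of the resulting sequence of spaces. We obtain a limit of $Y$, with a chart still denoted by $h$, in which every $\xi_j$ is attained. By density and the Arzel\`a--Ascoli theorem, every $\xi\ne0$ is attained.

Since $h$ is co-Lipschitz, $\|\xi\|_*=\Lip(\xi\circ h)$ is a norm. Let $V$ be $\RR^k$ with the dual norm. Then $h$ is $1$-Lipschitz as a map to $V$.

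Let $v$ be an exposed point of the unit ball. This means that $v$ is the only point of the ball with $\xi(v)=1$, for some $\xi$ with $\|\xi\|_*=1$. Along a line on which $\xi\circ h$ increases at unit speed, $h$ must move with velocity $v$. Following such lines one after another, we see that $h(B(x,r))$ contains $h(x)+ru$ for every convex combination $u$ of exposed points. These combinations are dense in the unit ball by Straszewicz's theorem \cite[Theorems 18.5 and 18.6]{Roc}. As $h(B(x,r))$ is compact, $h$ is a submetry.
\end{proof}

\section{Raising the rank}\label{sec:rank}

We prove Theorem \ref{thm:alternative} by induction on $k$. The case $k=0$ is Proposition \ref{prop:first}. Let $k\ge1$, and let $h:Y\to V$ be an affine submetry.

Fix an exposed point $v$ of the unit ball of $V$, and a functional $\xi$ of norm one which exposes it. The function $\ell=\xi\circ h$ is affine and $1$-Lipschitz. By Lemma \ref{lem:tight}, it defines a transitive pencil $\preceq$. Since $\xi$ exposes $v$,
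\begin{equation}\label{eq:v}
x\preceq y\iff h(y)-h(x)=d(x,y)\,v .
\end{equation}
Write $U(y)=\{z:y\preceq z\}$, which is a closed set. Call two points \emph{aligned} if their images under $h$ differ by a multiple of $v$. Points in the same leaf are aligned.

\begin{defn}
The direction $v$ is \emph{absorbing} if there is $T>0$ such that, for all aligned points $p\ne y$,
\begin{equation}\label{eq:absorb}
p\preceq z\ \text{ and }\ d(p,z)\ge T\,d(p,y)\quad\Longrightarrow\quad d(z,U(y))\le\tfrac12\,d(p,y).
\end{equation}
\end{defn}

The point $-v$ is exposed by $-\xi$, and its pencil is the reversed relation. So Theorem \ref{thm:alternative} follows from the next two lemmas, the second being applied to $v$ or to $-v$.

\subsection{Absorption forces injectivity}
\begin{lemma}\label{lem:injective}
If both $v$ and $-v$ are absorbing, then $h$ is injective.
\end{lemma}

\begin{proof}
Take $T$ valid for both directions. We first improve \eqref{eq:absorb} to an exact statement: for aligned $p,y$,
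\begin{equation}\label{eq:exact}
p\preceq z\ \text{ and }\ d(p,z)\ge2T\,d(p,y)\quad\Longrightarrow\quad y\preceq z .
\end{equation}
Let $\gamma$ be a geodesic from $p$ to $z$, and put $p_0=p$, $y_0=y$. Given aligned points $p_j\in\gamma$ and $y_j\neq p_j$, let $p_{j+1}$ be the point reached by advancing a distance $T\,d(p_j,y_j)$ along $\gamma$. By \eqref{eq:absorb} there is $y_{j+1}\succeq y_j$ with
\[
d(p_{j+1},y_{j+1})\le\tfrac12\,d(p_j,y_j).
\]
The new points are aligned. The total advance is at most $2T\,d(p,y)$, so we never run out of $\gamma$. Either $p_j=y_j$ at some stage, or both sequences converge to one point of $\gamma$. In both cases there is $p_*\in\gamma$ with $y\preceq p_*\preceq z$. This proves \eqref{eq:exact}. The same statement holds for the reversed relation.

Now let $h(p)=h(q)$. Since $h$ is a submetry, \eqref{eq:v} shows that there are points $z\succeq p$ arbitrarily far from $p$. By \eqref{eq:exact}, we can choose one with $z\succeq q$ as well.

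Follow a geodesic from $z$ to $q$, and let $x$ be its last point with $x\succeq p$. Suppose that $x\ne q$. Then
\[
d(p,x)=\ell(x)-\ell(p)=\ell(x)-\ell(q)=d(q,x)>0 .
\]
Choose $y$ on the geodesic, beyond $x$, with $2T\,d(x,y)\le d(p,x)$. The points $x$ and $y$ are aligned. The reversed form of \eqref{eq:exact} gives $y\succeq p$, contradicting the choice of $x$. Hence $x=q$ and $p\preceq q$. Since $\ell(p)=\ell(q)$, we conclude that $p=q$.
\end{proof}

\subsection{Failure of absorption gives a new coordinate}
\begin{lemma}\label{lem:new}
If $v$ is not absorbing, then some limit of $Y$ has a chart of rank $k+1$.
\end{lemma}

\begin{proof}
For every $i$ there are aligned points $p_i\ne y_i$ and a point $z_i\succeq p_i$ which violate \eqref{eq:absorb} with $T=i$. Rescale so that $d(p_i,y_i)\in[1,2]$. Then
\[
d(p_i,z_i)\ge i,\qquad d(z_i,U(y_i))>\tfrac12 .
\]

\emph{Step 1: a monotone function.} Define
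\[
u_i(x)=\sup_{x'\succeq x}d(x',U(y_i)).
\]
By transitivity, $u_i$ vanishes on $U(y_i)$, and $u_i(x')\le u_i(x)$ whenever $x\preceq x'$. Lemma \ref{lem:move} with $J=1$ gives $u_i(x)\le u_i(y)+C_0d(x,y)$ for all $x,y$. So $u_i$ is finite and $C_0$-Lipschitz.

Let $\gamma_i$ be a geodesic from $p_i$ to $z_i$. By monotonicity, $u_i\ge u_i(z_i)>1/2$ on $\gamma_i$. Moreover $u_i(p_i)\le2C_0$. Hence every point of $\gamma_i$ is within $2C_0$ of a point of $U(y_i)$. These two points are aligned.

Pass to a limit with base points $p_i$. We obtain a limit of $Y$ which carries:
\begin{enumerate}[label=(\alph*)]
\item an affine submetry $h$ onto $V$, and a pencil $\preceq$ with height $\ell=\xi\circ h$;
\item a Lipschitz function $u\ge0$, with $u(x')\le u(x)$ whenever $x\preceq x'$;
\item an ascending ray $\gamma$ on which $u\ge1/2$, each point of which is within $2C_0$ of an aligned point where $u=0$.
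\end{enumerate}
Here $\preceq$ is the limit of the relations. It may be smaller than the relation defined by \eqref{eq:v}, but the forward implication in \eqref{eq:v} still holds.

\emph{Step 2: a finer pencil.} By \ref{P3}, each $P_wu$ is non-increasing along $\preceq$. It is also non-negative, so it converges along $\gamma$. Pass to a second limit, with base points $\gamma(i)$, and call it $Y'$. Items (a) and (b) still hold. The ray becomes an ascending line $\gamma$ on which every $P_wu$ is constant. With $p=\gamma(0)$, item (c) gives a point $q$ such that
\begin{equation}\label{eq:witness}
h(p)-h(q)\in\RR v,\qquad u(p)\ge\tfrac12,\qquad u(q)=0 .
\end{equation}
Define a closed relation on $Y'$ by
\[
x\preceq' y\iff x\preceq y\ \text{ and }\ P_wu(x)=P_wu(y)\text{ for every word }w .
\]
We check that this is a pencil with height $\ell$. Property \ref{P1} is inherited. Let $x\preceq'y$. Along a $\preceq$-ascending geodesic from $x$ to $y$, each $P_wu$ is monotone with equal end values, hence constant. This gives \ref{P2}. Let $(X,X')$ be a coupling of $m^r_x$ and $m^r_y$ with $X\preceq X'$. Then $P_wu(X)\ge P_wu(X')$, and the two sides have the same mean because $P_rP_wu(x)=P_rP_wu(y)$. So they agree almost surely, for all $w$ at once. This gives \ref{P3}. The line $\gamma$ shows that $\preceq'$ is full.

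\emph{Step 3: the quotient.} Let $\pi:Y'\to Z$ be the quotient by $\preceq'$. It is admissible by Proposition \ref{prop:quotient}. The composition of $h$ with the projection to $V/\RR v$ is constant on the leaves. It descends to a $1$-Lipschitz map
\[
\bar h:Z\to V/\RR v,
\]
where the target has the quotient norm. This map is affine by \eqref{eq:push}. It is a submetry, because $\bar h\circ\pi$ is a submetry and $\pi$ is $1$-Lipschitz and onto.

The function $u$ is constant on the leaves too, so it descends to $Z$. By \eqref{eq:witness}, the points $\pi(p)$ and $\pi(q)$ are distinct and have the same image under $\bar h$. So $\bar h$ is not an isometry. Its target has dimension $k-1$. By the inductive hypothesis, some limit of $Z$ has a chart of rank $k$. The height $\ell$ is affine, so Lemma \ref{lem:pullback} gives a limit of $Y'$ with a chart of rank $k+1$.
\end{proof}

This completes the proof of Theorem \ref{thm:alternative}.

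\subsection{Proof of Theorem \ref{thm:exact}}
Let $k$ be the largest rank of a chart on a limit of $Y$. By Proposition \ref{prop:first} and property $(D_n)$, we have $1\le k\le n$. By Proposition \ref{prop:sharp}, some limit of $Y$ has an affine submetry onto a normed space of dimension $k$. By Theorem \ref{thm:alternative} and the maximality of $k$, this submetry is an isometry.\qed

\section{Applications}

\subsection{Graphs with Gaussian bounds}
We regard a connected graph $G$ as a length space with edges of length one. Let $N(x,r)$ be the number of vertices in $B(x,r)$. We say that $G$ has \emph{Gaussian bounds with constant $C$} if, for all vertices $x,y$, all $r>0$ and all $n\ge1$,
\begin{align*}
N(x,2r)&\le C\,N(x,r),\\
P^n_x(y)&\le\frac{C}{N(x,\sqrt n)}\,e^{-d(x,y)^2/(Cn)},\\
P^n_x(y)&\ge\frac{1}{C\,N(x,\sqrt n)}\,e^{-Cd(x,y)^2/n}\qquad\text{if }d(x,y)\le n/C .
\end{align*}

\begin{prop}\label{prop:graphs}
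For all $C$ and $\eps>0$ there are $c,\delta>0$ with the following property. Let $G$ have Gaussian bounds with constant $C$. Assume that for one integer $n\ge1/c$ we have $\diam G\ge\sqrt n/\delta$ and
\begin{equation}\label{eq:star}
W_1(P^n_x,P^n_y)\le(1+c)\,d(x,y)+c\sqrt n\qquad\text{for all vertices }x,y .
\end{equation}
Then every ball of radius $\sqrt n/\delta$ contains an $\eps$-normed ball of radius at least $\sqrt n$. The dimension of its model is positive and bounded in terms of $C$.
\end{prop}

\begin{proof}
For $r\ge\sqrt n$ put $j=\lceil r^2/n\rceil$, so that $r^2\le jn\le2r^2$. For a point $x$ of the metric graph, choose a nearest vertex $\hat x$ and set $m_x=P^{jn}_{\hat x}$.

Doubling and the upper bound give \ref{W1}, with $M$ depending only on $C$. If $sr\ge1$ and $y\in B(x,r)$, then doubling shows that $B(y,sr)$ contains at least $c_1s^DN(\hat x,\sqrt{jn})$ vertices, where $c_1$ and $D$ depend only on $C$. For large $n$, the lower bound applies to all these vertices. It gives $m_x(B(y,sr))\ge\theta(s)$ with $\theta(s)=c_2s^D$, where $c_2$ depends only on $C$.

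Let $\delta$ be given by Theorem \ref{thm:main} for these $\theta$, $M$ and $\eps$, and let $R=\sqrt n/\delta$. For $r\in[\delta R,R]$ we have $j\le\delta^{-2}+1$. By gluing couplings, \eqref{eq:star} implies $W_1(\mu P^n,\nu P^n)\le(1+c)W_1(\mu,\nu)+c\sqrt n$ for finitely supported $\mu,\nu$. Iterating,
\[
W_1(m_x,m_y)\le(1+c)^j\big(d(x,y)+1+jc\sqrt n\big).
\]
If $c$ is small enough in terms of $\delta$ and $C$, and $n\ge1/c$, this gives \ref{W3}. It also ensures $\delta r\ge1$, so that \ref{W2} holds. Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:groups}}
We use two classical facts about an infinite finitely generated virtually nilpotent group $\Gamma$.

First, its Cayley graphs satisfy volume doubling and the scale-invariant Poincar\'e inequality. The conjunction of these properties is invariant under quasi-isometries of bounded-degree graphs \cite{CSC}, and it implies Gaussian bounds for the lazy walk \cite{Del}.

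Second, by Pansu's theorem \cite{Pan}, the blow-downs of $\Gamma$ converge to a Carnot group $\Gamma_\infty$. Let $n_i$ be the ranks of the lower central quotients of a torsion-free nilpotent subgroup of finite index. Then $\Gamma_\infty$ has topological dimension $\sum_in_i$, and its non-empty open subsets have Hausdorff dimension $\sum_i i\,n_i$. The two dimensions agree only if $\Gamma$ is virtually abelian.

Suppose that (1) fails. Then for every $c>0$, inequality \eqref{eq:star} holds for some $n\ge1/c$. The graph $G$ is infinite and has Gaussian bounds. By Proposition \ref{prop:graphs}, it contains $\eps_i$-normed balls $B(z_i,r_i)$ with $\eps_i\to0$, $r_i\to\infty$ and models of bounded dimension.

Along a subsequence, $(G,d/r_i,z_i)$ converges to a space whose unit ball is isometric to the unit ball of a finite-dimensional normed space. This limit is bi-Lipschitz to $\Gamma_\infty$, because $G$ is quasi-isometric to $\Gamma$. Hence some non-empty open subset of $\Gamma_\infty$ has equal topological and Hausdorff dimension. So $\Gamma$ is virtually abelian, a contradiction.

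For (2), a bounded-degree graph of non-negative curvature has polynomial growth \cite{BCH,DLZ}. So $\Gamma$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gro}. Iterating the curvature inequality gives $W_1(P^n_x,P^n_y)\le d(x,y)$ for all $n$. By (1), $\Gamma$ is virtually abelian.\qed

\subsection{Proof of Theorem \ref{thm:tangents}}
In this proof, all models have dimension between $1$ and $\lceil\log_2(1/\theta(1/4))\rceil$. If $B(z,r)$ is $\eps$-normed and $x\in B(z,r/4)$, then $B(x,r/2)$ is $C\eps$-normed with the same model, for an absolute constant $C$. To see this, restrict the approximating map, translate it, and project radially onto the ball of radius $r/2$.

For $j\ge1$, let $E_j$ be the set of points which are not the center of any $j^{-2}$-normed ball of radius less than $1/j$. Apply Theorem \ref{thm:main} with $\eps=1/(Cj^2)$. Every ball of sufficiently small radius $R$ contains a ball of radius $\delta R/4$ which misses $E_j$, where $\delta$ depends only on $j$, $\theta$ and $M$. Since $\mm$ is doubling, the closure of $E_j$ has no density points. So it is $\mm$-null.

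If $x\notin\bigcup_jE_j$, there are radii $r_j<1/j$ such that $B(x,r_j)$ is $j^{-2}$-normed. After rescaling by $j/r_j$, these balls have radius $j$ and are approximated by their models with error $1/j$. Normed spaces of bounded dimension form a compact family. Hence a subsequence converges to a normed space $V$, which is a tangent cone at $x$.

Ahlfors $Q$-regularity passes to tangent cones, and it then forces $Q=\dim V$. If $X$ is bi-Lipschitz to a Carnot group, so is each of its tangent cones. The group then has equal topological and Hausdorff dimension, and it is abelian.\qed

\begin{thebibliography}{99}
\bibitem{BCH} S. Bai, H. Cheng and B. Hua, \emph{Bounded-degree graphs with nonnegative Ollivier--Ricci curvature have polynomial volume growth}, arXiv:2612.08697.
\bibitem{BB} C. Brena and E. Bru\`e, \emph{Ollivier--Ricci curvature on groups of polynomial growth}, arXiv:2608.14232.
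\bibitem{BHM} C. Brena, T. Hutchcroft and F. M\"unch, \emph{Transitive graphs of non-negative Ollivier--Ricci curvature have polynomial growth}, arXiv:2512.03968v2.
\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem{CSC} T. Coulhon and L. Saloff-Coste, \emph{Vari\'et\'es riemanniennes isom\'etriques \`a l'infini}, Rev. Mat. Iberoamericana 11 (1995).
\bibitem{Del} T. Delmotte, \emph{Parabolic Harnack inequality and estimates of Markov chains on graphs}, Rev. Mat. Iberoamericana 15 (1999).
\bibitem{DLZ} Y. Ding, S. Liu and C. Zhou, \emph{A short proof of polynomial growth under nonnegative Ollivier--Ricci curvature}, arXiv:2612.15157.
\bibitem{DM} B. K. Driver and T. Melcher, \emph{Hypoelliptic heat kernel inequalities on the Heisenberg group}, J. Funct. Anal. 221 (2005).
\bibitem{GMR} N. Gigli, A. Mondino and T. Rajala, \emph{Euclidean spaces as weak tangents of infinitesimally Hilbertian metric measure spaces with Ricci curvature bounded below}, J. Reine Angew. Math. 705 (2015).
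\bibitem{Gro} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).
\bibitem{HehlM} M. Hehl and F. M\"unch, \emph{Betti number estimates for non-negatively curved graphs}, arXiv:2503.11222.
\bibitem{HuaM} B. Hua and F. M\"unch, \emph{Every salami has two ends}, J. Reine Angew. Math. 821 (2025).
\bibitem{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
\bibitem{MW} F. M\"unch and R. K. Wojciechowski, \emph{Ollivier Ricci curvature for general graph Laplacians: heat equation, Laplacian comparison, non-explosion and diameter bounds}, Adv. Math. 356 (2019).
\bibitem{Oll09} Y. Ollivier, \emph{Ricci curvature of Markov chains on metric spaces}, J. Funct. Anal. 256 (2009).
\bibitem{Oll10} Y. Ollivier, \emph{A survey of Ricci curvature for metric spaces and Markov chains}, Adv. Stud. Pure Math. 57 (2010).
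\bibitem{Pan} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983).
\bibitem{RS} L. Rizzi and G. Stefani, \emph{Failure of curvature-dimension conditions on sub-Riemannian manifolds via tangent isometries}, J. Funct. Anal. 285 (2023).
\bibitem{Roc} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.
\end{thebibliography}

\end{document}
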